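\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\CM}{\mathit{CM}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{Tight Cumulative Memory Bounds for\\ Adaptive Classical and Quantum Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Beame and Kornerup showed how to turn Borodin--Cook time-space tradeoffs into lower bounds on cumulative memory, the total of the space held over all steps. Their theorem assumes a regular tradeoff, has a loss factor that depends on its shape, and charges each step for its worst input. We remove all three limitations. Our bound loses only an absolute constant, holds for almost every individual run of a classical or quantum algorithm that allocates memory adaptively, and persists when memory is measured by its information about the input.

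We also remove the assumption, made in their quantum bounds for sorting and Boolean matrix multiplication, that outputs appear on a fixed schedule. Every quantum algorithm that sorts $n$ numbers with $T$ queries and $S$ qubits has $T=\Omega(n^{3/2}/\sqrt S)$, and needs cumulative memory $\Omega(n^3/T)$. The best previous bound for general algorithms was $T=\tilde\Omega(n^{4/3}/S^{1/3})$. We give an algorithm that matches both of our bounds up to a constant factor for $\log^3 n\le S\le n/\log n$. For general quantum Boolean matrix multiplication we prove $T=\Omega(n^{5/2}/S^{1/4})$ and cumulative memory $\Omega(n^{10}/T^3)$. For classical sorting in any output order we prove the optimal bound $\Omega(n^2)$.
\end{abstract}

\section{Introduction}

An algorithm that rents its memory pays for what it holds at each step. The total is its \emph{cumulative memory} (CM), a measure that originated in work of Alwen and Serbinenko on password hashing~\cite{AS15}. It can be far below the product of time and maximum space, so a time-space tradeoff does not by itself limit it. Beame and Kornerup~\cite{BK23} showed that the standard proofs of such tradeoffs can nonetheless be made to bound CM, both for branching programs and for quantum circuits.

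Their bounds leave two ways for an algorithm to gain by adapting to its input. First, each step is charged for the largest memory used at that step on any input. An algorithm with one spike in memory at a data-dependent time may then be charged for the spike at every step, although no run pays for it twice. Second, for quantum sorting and Boolean matrix multiplication the circuit must be \emph{output-oblivious}: the step at which each output position is written is fixed in advance. We ask whether either kind of adaptivity can lower the cost.

\subsection*{Our Results}

We show that the lower bounds survive both kinds of adaptivity. Throughout, $\CM$ denotes the memory held by a single run, summed over its steps, and logarithms are base 2.

\subparagraph*{The general theorem}
Consider a problem that calls for $m$ outputs, and an input distribution $\mu$. The method of Borodin and Cook~\cite{BC82} starts from the following property, in which $m'\le m$, $C\ge1$, $K>1$, and $h$ is non-decreasing with positive integer values.
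\begin{description}
\item[(B)] For each integer $1\le k\le m'$, an algorithm that makes at most $h(k)$ queries to $x\sim\mu$ produces a valid set of at least $k$ outputs with probability at most $CK^{-k}$.
\end{description}

\begin{theorem}\label{thm:bc}
Suppose that (B) holds for classical (respectively, quantum) algorithms, and let $\max(1,\log C)\le\sigma<\frac13 m'\log K$. For every classical (respectively, quantum) algorithm and every $T$, the probability that a run on $x\sim\mu$ succeeds within $T$ steps and has
\[
\CM+\sigma T<\frac{\log K}{312}\,\min\Big\{m\,h\big(\lceil\sigma/\log K\rceil\big),\ m'\,h\big(\lceil m'/2\rceil\big)\Big\}
\]
is at most $2^{-\sigma}$.
\end{theorem}

Taking the largest $\sigma$ for which $\sigma T$ is at most half of the right side gives the bound that the Borodin--Cook method gives for the time-space product. Up to absolute constants in time and memory, this strengthens the general theorem of~\cite[Section 5]{BK23} in four ways.
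\begin{itemize}
\item That theorem has a loss factor, which is constant when $h$ is a power but can be logarithmic for other $h$. Ours has none.
\item We need no differentiability or concavity assumption on $h$, and do not need $m'=\omega(\log n)$.
\item The bound applies to individual runs. By Markov's inequality it therefore applies to expected time and expected CM.
\item For constant $C$ and constant success probability, the additive term is $O(T)$ rather than $O(T\log T)$.
\end{itemize}
The full version, Theorem~\ref{thm:general}, also allows the probability in (B) to decay more slowly than exponentially, and it bounds the cumulative \emph{information} that the memory holds about the input.

\subparagraph*{Classical computation}
We show that sorting $n$ numbers from $[n]$ on a random-access machine takes cumulative memory $\Omega(n^2)$ in whatever order the outputs appear (Theorem~\ref{thm:csort}). This removes a factor $\log n$ from~\cite{BC82,BK23} and matches the algorithm of Pagter and Rauhe~\cite{PR98}.

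\subparagraph*{Quantum computation}
We determine the time-space and cumulative memory complexities of quantum sorting for general algorithms. They are $T=\Theta(n^{3/2}/\sqrt S)$ and $\CM=\Theta(n^3/T)$. The lower bounds hold for all $S$ (Theorem~\ref{thm:qsort}), and the upper bounds for $\log^3n\le S\le n/\log n$ (Theorem~\ref{thm:upper}). We also extend the best output-oblivious tradeoffs for Boolean matrix multiplication to general algorithms, with the corresponding CM bounds (Theorem~\ref{thm:bmm}). Table~\ref{tab} summarizes these results.

We do not know whether the quantum bound for Boolean matrix multiplication is tight for intermediate $S$. We do not improve the exponents for finding collisions, and we do not treat single-output functions.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
Problem & Previous bound on $T$ & Our bound on $T$ & Our bound on CM\\ \hline
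Classical sorting & $\Omega(n^2/(S\log n))$ \cite{BC82} & $\Omega(n^2/S)$ & $\Omega(n^2)$\\ \hline
Quantum sorting & $\tilde\Omega(n^{4/3}/S^{1/3})$ \cite{BHK26} & $\Omega(n^{3/2}/\sqrt S)$ & $\Omega(n^3/T)$\\
 & $O((n\log n)^{3/2}/\sqrt S)$ \cite{Kla03} & $O(n^{3/2}/\sqrt S)$ & $O(n^3/T)$\\ \hline
Classical Boolean product & $\Omega(n^3/\sqrt S)$* \cite{BKW24} & $\Omega(n^3/\sqrt S)$ & $\Omega(n^6/T)$\\ \hline
Quantum Boolean product & $\Omega(n^{5/2}/S^{1/4})$* \cite{BKW24} & $\Omega(n^{5/2}/S^{1/4})$ & $\Omega(n^{10}/T^3)$\\ \hline
\end{tabular}
\caption{Bounds marked * are for output-oblivious algorithms only. All other lower bounds allow any output schedule. The theorems give the ranges of $S$ and $T$.}\label{tab}
\end{table}

\subsubsection*{Previous work}

\subparagraph*{Cumulative memory}
The closest work is~\cite{BK23}, whose framework we follow. Bergach~\cite{Ber26} adapted its $\Omega(n^2/\log n)$ bound for classical sorting to the memory used on individual inputs.

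\subparagraph*{Classical time-space tradeoffs}
Abrahamson extended the Borodin--Cook method to average-case costs~\cite{Abr91} and applied it to Boolean products of sparse random matrices~\cite{Abr90}. Beame~\cite{Bea91} proved $TS=\Omega(n^2)$ for sorting when the outputs appear in sorted order.

\subparagraph*{Quantum time-space tradeoffs}
Klauck, \v Spalek and de Wolf~\cite{KSdW07} proved $T^2S=\Omega(n^3)$ for sorting on a fixed schedule in sorted order. Hamoudi and Magniez~\cite{HM23} gave a second proof, and~\cite{BK23} allowed any fixed schedule. Beame, Holman and Kornerup~\cite{BHK26} recently gave the first bound for general algorithms, $T=\Omega(n^{4/3}\log\log n/(S^{1/3}\log n))$, by combining a noise operator with recording queries. Beame, Kornerup and Whitmeyer proved the output-oblivious bounds for Boolean matrix multiplication~\cite{BKW24}, and later observed that their selective direct product theorems do not suffice to remove that restriction for either problem~\cite{BKW26}.

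\subsubsection*{Our methods}

The proof in~\cite{BK23} cuts a computation into blocks whose ends depend on its memory profile. We make no such cut. We consider all time windows at a sequence of scales, and a covering argument shows that a successful run has many windows rich in outputs. Such a window is unlikely to begin with little memory. Since the windows are fixed in advance, the memory may depend on the run.

For quantum sorting we use the idea of~\cite{BHK26} that a short quantum computation cannot produce answers that are destroyed by a little noise. The new ingredient is to choose the noise according to the answer. We perturb values in a gap of length $\gamma$ between two outputs at rate about $\gamma^{-1/2}$. A potential function in the style of the multiplicative adversary method~\cite{Spa08} shows that the cost per query is only the root mean square of this rate. H\"older's inequality then pays for the algorithm's freedom to choose the gaps.

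\subparagraph*{Road map}
Section~\ref{sec:prelim} fixes the model. Sections~\ref{sec:csort} and~\ref{sec:qsort} establish Property (B) for classical and quantum sorting and apply Theorem~\ref{thm:bc}. Section~\ref{sec:general}, which is independent of them, proves the general theorems. Section~\ref{sec:apps} gives further applications. The sorting algorithm is in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subparagraph*{Algorithms}
An algorithm has read-only input $x\in D^n$ and a write-only classical output tape. After step $t$ it holds $S_t$ qubits, including any classical data. The number $S_t$ is a classical random variable, with $S_0=0$ and $S_t=0$ once the algorithm has halted. In one step the algorithm makes one query and performs arbitrary input-independent operations and measurements, using unlimited scratch space. It may write any number of outputs, and it chooses how many qubits to keep. It knows $t$ and $S_t$ for free. The cumulative memory of a run is $\CM=\sum_tS_t$. The algorithm has space $S\ge1$ if always $S_t\le S$.

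A quantum query is a unitary $\sum_i\ket i\bra i\otimes U_{i,x_i}$. This includes the usual XOR query and can be simulated by two of them. The proofs in Section~\ref{sec:general} work with either convention.

Classical algorithms have bits and classical queries instead. A branching program with layers $L_t$ is the special case $S_t=\lceil\log|L_t|\rceil\le2\log|L_t|$, so our model contains both models of~\cite{BK23}. Our probability bounds are for fixed input distributions, so they also hold for random mixtures of algorithms.

\subparagraph*{Problems}
For each input, a problem specifies which sets of outputs are \emph{valid}. Every subset of a valid set must be valid. A run \emph{succeeds} if the set of all its outputs is valid and has at least $m$ elements. For a function $f$ with $m$ coordinates, the valid sets consist of pairs $(j,f_j(x))$. In particular, a sorting algorithm writes pairs $(r,y)$, stating that $y$ is the $r$-th smallest input, in any order and at any times.

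We use the following fact, due to Aaronson~\cite{Aar05}, in the manner of~\cite{KSdW07}.

\begin{proposition}\label{prop:mixed}
Let $\rho$ be a positive semidefinite operator on $r$ qubits with trace at most 1. Any event of a computation started in $\rho$ has at most $2^r$ times the probability that it has when the computation is started in the maximally mixed state.
\end{proposition}
\begin{proof}
We have $\rho\preceq I=2^r\cdot(I/2^r)$.
\end{proof}

\section{Cumulative memory complexity of classical sorting}\label{sec:csort}

We derive both sorting lower bounds from one counting problem.

\begin{definition}
Let $N$ be even. In the \emph{prefix count problem}, $x$ is uniform in $[N]^{144N}$, and the $m=N/2$ required outputs are the pairs $(v,F_x(v))$ for $v\in[N/2]$, where $F_x(v)=|\{i:x_i\le v\}|$.
\end{definition}

\begin{lemma}\label{lem:reduce}
An algorithm for sorting $n$ numbers from $[n]$ yields one for prefix counts with $N=2\lfloor n/290\rfloor$. Each correct run becomes a successful run with the same time and memory.
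\end{lemma}
\begin{proof}
Sort the list consisting of the numbers $2x_i-1$, one copy of $2v$ for each $v\in[N/2]$, and enough copies of $n$ to reach length $n$. Each entry depends on at most one $x_i$. The value $2v$ occurs once and has rank $F_x(v)+v$. When the algorithm writes $(r,2v)$ with $v\le N/2$, write $(v,r-v)$.
\end{proof}

We call the distribution of this list $\mu_n$. Appending to each entry its index makes the entries distinct, so our lower bounds also apply to distinct inputs from $[n^2]$ and to ranking.

For a set $Q=\{v_1<\dots<v_k\}\subseteq[N/2]$, put $v_0=0$ and define the \emph{gaps} $G_j=(v_{j-1},v_j]$, of lengths $\gamma_j=v_j-v_{j-1}$, for $j\in[k]$. Put $G_0=(v_k,N]$, so that $|G_0|\ge N/2$. Stating the prefix counts on $Q$ is the same as stating how many inputs lie in each of $G_1,\dots,G_k$. The next lemma, a standard Fourier estimate, says that such counts are hard to predict.

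\begin{lemma}\label{lem:anti}
Let $J_1,\dots,J_\ell\in\{0,\dots,k\}$ be independent, with $\Pr[J_i=j]\ge p_j>0$ for all $i,j$. Suppose that $\sum_{j\ge1}p_j\le2p_0$. Then the vector $(|\{i:J_i=j\}|)_{j\in[k]}$ takes each value with probability at most $\prod_{j=1}^k(\ell p_j)^{-1/2}$.
\end{lemma}
\begin{proof}
Let $\xi\in[-\pi,\pi]^k$ and $\xi_0=0$. In the law of $J_i$, for each $j\ge1$, pair mass $p_j/2$ at $j$ with mass $p_j/2$ at $0$. The hypothesis ensures that there is enough mass at $0$. Since $1-\cos(\xi_j/2)\ge\xi_j^2/\pi^2$,
\[
\big|\E\,e^{\mathrm i\xi_{J_i}}\big|\le1-\sum_{j\ge1}p_j\big(1-\cos(\xi_j/2)\big)\le\exp\Big(-\sum_{j\ge1}p_j\xi_j^2/\pi^2\Big).
\]
By Fourier inversion, each value has probability at most
\[
\prod_{j=1}^k\frac1{2\pi}\int_{\mathbb R}e^{-\ell p_j\xi_j^2/\pi^2}\,d\xi_j=\prod_{j=1}^k\frac{\sqrt\pi}{2\sqrt{\ell p_j}}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:csort}
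There is a $c>0$ such that the following holds for large $n$, all $T$, and $1\le\sigma\le cn$. A classical algorithm sorts $x\sim\mu_n$ within $T$ steps with $\CM+\sigma T<cn^2$ with probability at most $2^{-\sigma}$. In particular, a machine that holds $\Omega(\log n)$ bits at each step and sorts with probability $n^{-O(1)}$ needs cumulative memory $\Omega(n^2)$.
\end{theorem}
\begin{proof}
Consider a decision tree of height $72N$ that states $k$ prefix counts. At each leaf the set $Q$ is fixed, and at least $72N$ coordinates are unread and uniform. Condition on all but $72N$ unread coordinates and apply Lemma~\ref{lem:anti} with $p_j=\gamma_j/N$ and $p_0=1/2$. The stated counts are correct with probability at most $72^{-k/2}\le2^{-k}$. Thus (B) holds with $h(k)=72N$, $m'=m$, $C=1$ and $K=2$. Theorem~\ref{thm:bc} and Lemma~\ref{lem:reduce} give the first statement.

For the second, take $\sigma=O(\log n)$ with $2^{-\sigma}$ below the success probability, and take $T=\lfloor cn^2/(2\sigma)\rfloor$. Some correct run has $\CM\ge cn^2/2$ or lasts more than $T$ steps. In the latter case $\CM=\Omega(T\log n)=\Omega(n^2)$.
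\end{proof}

\section{Quantum cumulative memory complexity of sorting}\label{sec:qsort}

A quantum algorithm leaves no coordinate unread. We supply the randomness that Lemma~\ref{lem:anti} needs by adding noise to the input after the algorithm has answered.

\begin{definition}
Let $\nu$ be a distribution on $D$ with full support. A \emph{noise} is a symmetric function $a:D\times D\to[0,1/4]$. Its \emph{strength} is $(\E_{u,v\sim\nu}\,a(u,v)^2)^{1/2}$, where $u,v$ are independent. To form an \emph{$a$-noisy copy} of $x\in D^\ell$, independently for each $i$ draw $v\sim\nu$ and replace $x_i$ by $v$ with probability $a(x_i,v)$.
\end{definition}

\begin{lemma}\label{lem:noise}
Suppose that a quantum algorithm makes at most $t$ queries to $x\sim\nu^\ell$ and returns an outcome $y$, which asserts that $x$ lies in a set $E_y$. Partition the outcomes into classes. For each class $b$, let $a_b$ be a noise of strength at most $\eta$, and let $\theta_b\ge0$ be such that, whenever $y\in b$ and $x\in E_y$, an $a_b$-noisy copy of $x$ lies in $E_y$ with probability at most $\theta_b$. Then for every integer $q\ge1$,
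\[
\Pr[x\in E_y]\le\exp\big(2^{q+2}\eta t\big)\Big(\sum_b\theta_b^q\Big)^{1/q}.
\]
\end{lemma}

\begin{proof}
Defer all measurements, and hold the input in a register with initial state $\ket\nu^{\otimes\ell}$, where $\ket\nu=\sum_u\sqrt{\nu(u)}\ket u$. Let $\psi$ be the final joint state.

Fix a class $b$ and write $a=a_b$. Let $P$ be the transition matrix of the noise on one coordinate, and put $M(u,v)=\sqrt{\nu(u)}\,P(u,v)/\sqrt{\nu(v)}$. Then $M=\Delta+V$, where $\Delta$ is diagonal and
\[
\Delta(u,u)=1-\sum_va(u,v)\nu(v)\ge\tfrac34,\qquad V(u,v)=a(u,v)\sqrt{\nu(u)\nu(v)}.
\]
The Frobenius norm of $V$ is the strength of $a$, so $\|V\|\le\min(\eta,1/4)$. Since $M$ is symmetric and similar to a stochastic matrix, $\frac12I\preceq M\preceq I$. Also $M\ket\nu=\ket\nu$. Let $\calN_b=M^{\otimes\ell}$, acting on the input register.

\begin{claim}\label{cl:growth}
$\bra\psi\calN_b^{-q}\ket\psi\le\exp(q2^{q+2}\eta t)$.
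\end{claim}
\begin{proof}[Proof of Claim]
The expectation of $\calN_b^{-q}$ is initially 1, and input-independent unitaries do not change it. A query to index $i$ acts as $U=\sum_uU_{i,u}\otimes\ket u\bra u$ on the algorithm's registers and the $i$-th coordinate. This commutes with $\Delta$, so $\|[M,U]\|\le2\eta$. From $[M^{-1},U]=-M^{-1}[M,U]M^{-1}$ we get $\|[M^{-1},U]\|\le8\eta$, and hence
\[
\|[M^{-q},U]\|\le q2^{q-1}\cdot8\eta=:\delta.
\]
Therefore $U^\dagger M^{-q}U\preceq M^{-q}+\delta I\preceq(1+\delta)M^{-q}$. Tensoring with $M^{-q}$ on the other coordinates and summing over the orthogonal values of $i$ shows that each query multiplies the expectation by at most $1+\delta$.
\end{proof}

Let $\psi_y$ be the component of $\psi$ with outcome $y$. Put $\psi_b=\sum_{y\in b}\psi_y$ and $\pi_b=\|\psi_b\|^2$. Let $\Pi_y$ project the input register onto $E_y$. For $y\in b$, the symmetric matrix $\Pi_y\calN_b\Pi_y$ is similar to the restriction of $P^{\otimes\ell}$ to $E_y$, whose row sums are at most $\theta_b$. So its norm is at most $\theta_b$, and
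\[
\|\Pi_y\psi_y\|^2\le\|\Pi_y\calN_b^{1/2}\|^2\,\|\calN_b^{-1/2}\psi_y\|^2\le\theta_b\bra{\psi_y}\calN_b^{-1}\ket{\psi_y}.
\]
The projections onto outcomes commute with $\calN_b$. Summing over $y\in b$ and applying Jensen's inequality to the spectral measure of $\calN_b^{-1}$, we obtain
\[
\sum_{y\in b}\|\Pi_y\psi_y\|^2\le\theta_b\,\pi_b^{1-1/q}\bra{\psi_b}\calN_b^{-q}\ket{\psi_b}^{1/q}\le\theta_b\,\pi_b^{1-1/q}\bra\psi\calN_b^{-q}\ket\psi^{1/q}.
\]
Apply Claim~\ref{cl:growth} and sum over $b$. Since $\sum_b\pi_b=1$, H\"older's inequality gives $\sum_b\theta_b\pi_b^{1-1/q}\le(\sum_b\theta_b^q)^{1/q}$.
\end{proof}

The case $q=1$ is a union bound over the classes. It is too weak for sorting, because a gap of length $\gamma$ will contribute only a factor $\gamma^{-1/4}$ to $\theta_b$. With $q=8$ the sum over $\gamma$ converges.

\begin{lemma}\label{lem:qprefix}
For $1\le k\le N/2$, a quantum algorithm with at most $\sqrt{kN}/512$ queries produces $k$ correct prefix counts, at positions of its own choice, with probability at most $2^{-k}$.
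\end{lemma}
\begin{proof}
We may assume that the algorithm always states counts at exactly $k$ distinct positions. Classify its outcomes by the set $Q$ of these positions. For the class $Q$, define
\[
\varphi(v)=\begin{cases}\frac14\gamma_j^{-1/2}&\text{if }v\in G_j,\ j\ge1,\\[2pt] \frac14\sqrt{k/N}&\text{if }v\in G_0,\end{cases}
\qquad a_Q(u,v)=\max(\varphi(u),\varphi(v)).
\]
Each of the $k$ gaps contributes $1/(16N)$ to $\E\varphi^2$, and $G_0$ contributes at most $k/(16N)$. Hence $\E a_Q^2\le2\E\varphi^2\le k/(4N)$, and we can take $\eta=\frac12\sqrt{k/N}$.

Whatever its original value, a noisy coordinate equals $v$ with probability at least $\varphi(v)/N$. It thus lands in $G_j$ with probability at least $p_j=\sqrt{\gamma_j}/(4N)$ for $j\ge1$, and in $G_0$ with probability at least $p_0=\frac18\sqrt{k/N}$. By Cauchy--Schwarz, $\sum_{j\ge1}p_j\le\sqrt{kN}/(4N)=2p_0$. Lemma~\ref{lem:anti} with $\ell=144N$ therefore lets us take
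\[
\theta_Q=6^{-k}\prod_{j=1}^k\gamma_j^{-1/4}.
\]
The gap lengths determine $Q$, so
\[
\sum_Q\theta_Q^8\le6^{-8k}\Big(\sum_{\gamma\ge1}\gamma^{-2}\Big)^k=6^{-8k}(\pi^2/6)^k.
\]
For $q=8$ and $t\le\sqrt{kN}/512$ we have $2^{q+2}\eta t\le k$. Lemma~\ref{lem:noise} bounds the success probability by $\big(e\,(\pi^2/6)^{1/8}/6\big)^k<2^{-k}$.
\end{proof}

\begin{theorem}\label{thm:qsort}
There is a $c>0$ such that the following holds for large $n$ and all $T\ge n$. A quantum algorithm sorts $x\sim\mu_n$ within $T$ steps with $\CM<cn^3/T$ with probability at most $2^{1-cn^3/T^2}$.

Consequently, a bounded-error sorting algorithm with time $T$ and space $S$ has $T^2S=\Omega(n^3)$. If $T\le cn^{3/2}$ then it has a run with cumulative memory $\Omega(n^3/T)$.
\end{theorem}
\begin{proof}
Lemma~\ref{lem:qprefix} is Property (B) with $h(k)=\lfloor\sqrt{kN}/512\rfloor$, $m'=m=N/2$, $C=1$ and $K=2$. By Theorem~\ref{thm:bc} and Lemma~\ref{lem:reduce}, there is a $c_1>0$ such that, for $1\le\sigma<N/6$, a correct run within $T$ steps with $\CM+\sigma T<c_1n^{3/2}\sqrt\sigma$ has probability at most $2^{-\sigma}$.

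Put $\sigma=cn^3/T^2$, where $c\le\min(c_1^2/4,10^{-3})$. If $\sigma<1$, the first statement is trivial. Otherwise $1\le\sigma\le cn<N/6$, and $c_1n^{3/2}\sqrt\sigma-\sigma T\ge cn^3/T$, which proves it.

For the consequences, Lemma~\ref{lem:qprefix} with $k=N/2$ gives $T=\Omega(n)$, so we may assume $T\ge n$. If $T\le cn^{3/2}$ then $\sigma\ge2$, and some run has $TS\ge\CM\ge cn^3/T$. For larger $T$ the bound on $T^2S$ is immediate.
\end{proof}

For $T>cn^{3/2}$ the quantity $n^3/T$ is $O(T)$, so an algorithm that holds a qubit for $T$ steps pays this much in any case. The following theorem, proved in Appendix~\ref{app}, shows that the lower bounds are tight.

\begin{theorem}\label{thm:upper}
For $\log^3n\le S\le n/\log n$, a quantum algorithm sorts $n$ numbers from $[n^{O(1)}]$ with error $O(1/n)$, using $O(S)$ qubits and $T=O(n^{3/2}/\sqrt S)$ queries. Its cumulative memory is $O(n^3/T)$.
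\end{theorem}

\section{General methods for adaptive cumulative memory lower bounds}\label{sec:general}

We replace (B) by a hypothesis that gives, at each scale of memory, a number of queries and a number of outputs. Let $\sigma\ge1$ and $s_a=2^a\sigma$ for $0\le a\le L$. Let $h_0\le\dots\le h_L$ be positive integers, and let $0<g_0\le\dots\le g_L<g_{L+1}=m$ be reals.
\begin{description}
\item[(M)] For each $a\le L$, an algorithm that makes at most $h_a$ queries to $x\sim\mu$ produces a valid set of more than $g_a$ outputs with probability at most $4^{-s_a}$.
\end{description}
The Borodin--Cook argument says that space $s_a$ requires time about $mh_a/g_a$. We show that cumulative memory is at least the smallest of the corresponding time-space products, in the form
\[
\Lambda=m\cdot\min_{0\le a\le L}\frac{s_ah_a}{g_{a+1}}.
\]
Let $I_t$ be the quantum mutual information between $x\sim\mu$ and the memory after step $t$. The memory here includes $S_t$ and whether the algorithm has halted.

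\begin{theorem}\label{thm:general}
Suppose that (M) holds for classical (respectively, quantum) algorithms. For every algorithm of that kind and every $T$:
\begin{itemize}
\item[(a)] The probability that a run on $x\sim\mu$ succeeds within $T$ steps and has $\CM+\sigma T<\Lambda/52$ is at most $2^{-\sigma}$.
\item[(b)] If the algorithm succeeds within $T$ steps with probability $p>4^{-\sigma}$, then $\sum_{t=1}^{T-1}I_t+\sigma T\ge p\Lambda/12$.
\end{itemize}
\end{theorem}

\begin{proof}
Stop the algorithm after $T$ steps. If $T<h_L$, then by (M) it succeeds with probability at most $4^{-\sigma}$, and there is nothing to prove. So assume $T\ge h_L$. Add idle steps before the start and after the end, with $S_t=I_t=0$ for $t\le0$.

For $-T<t<T$, the \emph{$a$-window at $t$} consists of steps $t+1,\dots,t+h_a$. Call it \emph{rich} if the outputs written in it form a valid set of size more than $g_a$, and \emph{poor} otherwise. Let $Z_t$ be the largest $s_a$ for which the $a$-window at $t$ is rich, or $0$ if there is none.

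\begin{claim}\label{cl:cover}
Every successful run has $\Lambda\le4\sigma T+4\sum_tZ_t$.
\end{claim}
\begin{proof}[Proof of Claim]
On a successful run every set of outputs is valid, so a poor $a$-window has at most $g_a$ distinct outputs. Let $B_a$ be the number of rich $a$-windows. We first show that
\begin{equation}\label{eq:cover}
m\le\frac{4g_0T}{h_0}+2\sum_{a=0}^L\frac{g_{a+1}B_a}{h_a}.
\end{equation}
Define the \emph{level} of a step $\tau\in[T]$ as the least $a$ such that $\tau$ lies in a poor $a$-window. If some step has no level, then all $h_L$ of the $L$-windows containing it are rich. Then $B_L\ge h_L$, and the last term of \eqref{eq:cover} is at least $m$. So suppose that every step has a level.

Consider an interval of at most $h_a$ steps. Any $a$-window that meets it contains one of its endpoints. For each endpoint, choose the poor $a$-window containing it that reaches furthest into the interval, if there is one. These windows cover all steps of level $a$ in the interval. Those steps therefore write at most $2g_a$ distinct outputs.

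The steps of level $0$ are covered by $\lceil T/h_0\rceil\le2T/h_0$ intervals of length $h_0$, which gives the first term of \eqref{eq:cover}. For $a\ge1$, cover the steps of level $a$ greedily by intervals of length $h_{a-1}\le h_a$, starting each at the first step of level $a$ not yet covered. Each starting step lies in $h_{a-1}$ rich $(a-1)$-windows, and no $(a-1)$-window contains two starting steps. So there are at most $B_{a-1}/h_{a-1}$ intervals, and the steps of level $a$ write at most $2g_aB_{a-1}/h_{a-1}$ distinct outputs. This proves \eqref{eq:cover}.

Multiply \eqref{eq:cover} by $\Lambda/m$, and use $g_0\le g_1$ and $\Lambda g_{a+1}/(mh_a)\le s_a$. This gives $\Lambda\le4\sigma T+2\sum_as_aB_a$. Since the $s_a$ double, $\sum_as_aB_a\le2\sum_tZ_t$.
\end{proof}

For (a), fix $t$, $a$ and an integer $r\ge0$. Suppose that we start the $a$-window at $t$ from a maximally mixed memory of $r$ qubits. This is an algorithm with at most $h_a$ queries, so (M) applies to it. Applying Proposition~\ref{prop:mixed} for each $x$ and averaging, the probability in the real run that $S_t=r$ and the window is rich is at most $2^r4^{-s_a}$. Summing over $r<s_a$ gives at most $2^{1-s_a}$. Therefore $Y_t=Z_t\cdot\mathbf 1[Z_t>S_t]$ satisfies
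\[
\E Y_t\le2\sum_as_a2^{-s_a}\le2\sigma2^{-\sigma}\sum_{a\ge0}2^{a+1-2^a}\le6\sigma2^{-\sigma}.
\]
There are fewer than $2T$ values of $t$. By Markov's inequality, $\sum_tY_t\le12\sigma T$ except with probability $2^{-\sigma}$. In that case, since $Z_t\le S_t+Y_t$, Claim~\ref{cl:cover} shows that a successful run has $\Lambda\le4\,\CM+52\sigma T$.

For (b), note that $Z_t$ is obtained by applying a channel to the joint state of $x$ and the memory after step $t$. Let $\mathcal P$ be its law, and let $\mathcal Q$ be its law when the same channel is applied to the product of the two marginals. Relative entropy is monotone under channels, so $D(\mathcal P\|\mathcal Q)\le I_t$. Under $\mathcal Q$ the windows start from a state that is independent of $x$, so (M) gives $\E_{\mathcal Q}2^{Z_t}\le1+\sum_a2^{-s_a}\le2$. The Donsker--Varadhan inequality now yields
\[
\E_{\mathcal P}Z_t\le D(\mathcal P\|\mathcal Q)+\log\E_{\mathcal Q}2^{Z_t}\le I_t+1.
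\]
Taking expectations in Claim~\ref{cl:cover} gives $p\Lambda\le4\sigma T+4\sum_tI_t+8T$.
\end{proof}

\begin{remark}
The bound cannot be improved when the underlying tradeoff is tight. Suppose that, for the $a$ that attains the minimum in $\Lambda$, the problem can be solved in space $O(s_a)$ and time $T=O(mh_a/g_{a+1})$. Since $\sigma\le s_a$, that algorithm has $\CM+\sigma T=O(\Lambda)$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:bc}]
Put $g(s)=(2s+\log C)/\log K$. For $s\ge\sigma$ this lies between $2s/\log K$ and $3s/\log K$, so $g(\sigma)<m'$. Let $L$ be the largest index with $g(s_L)<m'$. For $a\le L$, set
\[
g_a=g(s_a),\qquad k_a=\lfloor g_a\rfloor+1\le m',\qquad h_a=h(k_a).
\]
Since $CK^{-k_a}\le4^{-s_a}$, Property (B) implies (M).

For $a<L$ we have $g_{a+1}\le6s_a/\log K$, so the $a$-th term of $\Lambda$ is at least $\frac16m\,h(\lceil\sigma/\log K\rceil)\log K$. For $a=L$ we have $2g_L\ge g(2s_L)\ge m'$. Hence $k_L\ge\lceil m'/2\rceil$ and $s_L\ge\frac16m'\log K$, so the last term, $s_Lh_L$, is at least $\frac16m'h(\lceil m'/2\rceil)\log K$. Now apply Theorem~\ref{thm:general}(a).
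\end{proof}

\section{Further applications of the general theorems}\label{sec:apps}

\paragraph*{Known instances of Property (B)}
Theorem~\ref{thm:bc} gives per-run versions of the bounds in~\cite{BK23} for unique elements, matrix-vector products, matrix multiplication and collisions, from the same instances of (B). For example, Hamoudi and Magniez~\cite{HM23} show that, for some $\delta>0$ and all $j\le n/8$, making $\delta j^{2/3}n^{1/3}$ quantum queries to a random function with range $[n]$ finds $j$ disjoint collisions with probability at most $2^{1-j}$. For the problem of finding $k\le n/8$ disjoint collisions, take $\sigma=ck^3n/T^3$ with $c$ small. When $T\ge k^{2/3}n^{1/3}$ and $\sigma\ge1$, a successful run within $T$ steps with $\CM<ck^3n/T^2$ has probability at most $2^{-\sigma}$.

Our theorems need a single distribution $\mu$. The quantum bounds of~\cite{BK23} for sorting and Boolean matrix multiplication instead choose a distribution for each block from its fixed output positions. Lemma~\ref{lem:qprefix} avoids this for sorting, and we now avoid it for the other problem.

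\paragraph*{Boolean matrix multiplication}
The input is a pair of $n\times n$ Boolean matrices $A,B$, and the outputs are the entries $(A\bullet B)_{ij}=\bigvee_l(A_{il}\wedge B_{lj})$.

\begin{theorem}\label{thm:bmm}
There is a $c>0$ such that the following holds for every bounded-error algorithm for $A\bullet B$ with time $T$ and space $S$.
\begin{itemize}
\item[(a)] A quantum algorithm has $T=\Omega(n^{5/2}/S^{1/4})$. If $T\le cn^{5/2}$, it has a run with $\CM=\Omega(n^{10}/T^3)$.
\item[(b)] A classical algorithm has $T=\Omega(n^3/\sqrt S)$. If $T\le cn^3$, it has a run with $\CM=\Omega(n^6/T)$.
\end{itemize}
\end{theorem}

We multiply sparse random matrices by fixed expanders. Let $n'=\lfloor n/2\rfloor$, let $d$ be an integer with $2\le d\le n'/2^{14}$, and put $w=\lfloor n'/(2^{12}d)\rfloor\ge4$.

\begin{lemma}\label{lem:exp}
There are sets $W_1,\dots,W_n\subseteq[n']$, each of size at most $w$, such that $|\bigcup_{j\in J}W_j|\ge\frac w2\min(|J|,d)$ for all $J\subseteq[n]$.
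\end{lemma}
\begin{proof}
Form each $W_j$ from $w$ independent uniform samples. It suffices to consider $|J|=r\le d$. Put $u=wr/n'\le2^{-12}$. A given $J$ fails only if more than half of its $wr$ samples repeat earlier ones, which has probability at most $(4u)^{wr/2}$. There are at most $(3ew/u)^r$ such sets $J$. The product is $\big(12ew(4u)^{w/2-1}\big)^r<4^{-r}$, and these bounds sum to less than 1.
\end{proof}

Let $X,Y\in\{0,1\}^{n\times n'}$ have independent entries, each equal to 1 with probability $p=1/(20w)$. For $l\in[n']$, set
\[
A_{il}=X_{il},\qquad B_{lj}=\mathbf 1[l\in W_j],\qquad A_{i,n'+l}=\mathbf 1[l\in W_i],\qquad B_{n'+l,j}=Y_{jl},
\]
and set any remaining entries to 0. Then $(A\bullet B)_{ij}=0$ exactly when $X_{il}=0$ for all $l\in W_j$ and $Y_{jl}=0$ for all $l\in W_i$. Call a set $E$ of positions valid if the product vanishes on it. The next lemma separates heavy rows and columns from light ones, in the spirit of the coloring argument of~\cite{BKW24}.

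\begin{lemma}\label{lem:zeros}
If $|E|\ge d^2$, then $E$ is valid exactly when a certain set of at least $wd\sqrt{|E|}/4$ entries of $X$ and $Y$ are all 0.
\end{lemma}
\begin{proof}
Let $E_i$ and $E^j$ be the parts of $E$ in row $i$ and column $j$. By Lemma~\ref{lem:exp}, the number of entries forced to be 0 is at least $wR/2$, where
\[
R=\sum_i\min(|E_i|,d)+\sum_j\min(|E^j|,d).
\]
Suppose that $\alpha$ rows and $\beta$ columns contain more than $d$ elements of $E$. If $\alpha\beta\ge|E|/2$, then $R\ge(\alpha+\beta)d\ge d\sqrt{|E|}$. Otherwise, at least half of $E$ lies in one of the other rows or one of the other columns, so $R\ge|E|/2\ge d\sqrt{|E|}/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bmm}]
Let $n$ be large, and keep only the outputs that report a 0. Each entry of the product is 1 with probability at most $2wp=1/10$. So with probability at least $4/5$ there are at least $m=\lceil n^2/2\rceil$ zeros, and an algorithm with error $1/3$ succeeds with probability more than $1/2$.

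Set $\sigma=d^2$ and $g_a=(1000s_a/d)^2$, and let $L$ be the last index with $g_L<m$. The bound on $d$ ensures that $g_0<m$. By Lemma~\ref{lem:zeros}, a set of more than $g_a$ outputs asserts that at least $250ws_a$ specified entries are 0.

For (a), use Lemma~\ref{lem:noise} with one class and $q=1$. Use the noise that has value $1/4$ on $(0,1)$ and $(1,0)$ and value 0 elsewhere. Its strength is at most $\sqrt{p/8}$, and it turns a 0 into a 1 with probability $p/4$. Put $h_a=\lfloor s_a/(2\sqrt p)\rfloor\ge s_a\sqrt w$. With $h_a$ queries, a valid set of more than $g_a$ outputs is produced with probability at most
\[
\exp(3\sqrt p\,h_a)\,(1-p/4)^{250ws_a}\le\exp(1.5s_a-3.125s_a)\le4^{-s_a}.
\]
So (M) holds. Taking $d$ as large as allowed and $a=0$ shows that $T=\Omega(n^2)$, so we may assume $T\ge n^2$. For general $d$ we have $g_{a+1}\le(2000s_a/d)^2$ for all $a\le L$, and therefore
\[
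\Lambda=\Omega(n^2d^2\sqrt w)=\Omega(n^{5/2}d^{3/2}).
\]
By Theorem~\ref{thm:general}(a), some run has $\CM+d^2T\ge c_1n^{5/2}d^{3/2}$, for an absolute $c_1>0$. Take $d=\lfloor c_2n^5/T^2\rfloor$, with $c_2\le c_1^2/4$ a small constant. This value is allowed when $n^2\le T\le cn^{5/2}$ and $c$ is small. It gives $\CM\ge\frac12c_1n^{5/2}d^{3/2}=\Omega(n^{10}/T^3)$. The tradeoff follows from $\CM\le TS$, and it is immediate for larger $T$.

For (b), put $h_a=ws_a$. At each leaf of a decision tree of this height, at least $249ws_a$ of the specified entries are unread. They are all 0 with probability at most $(1-p)^{249ws_a}\le4^{-s_a}$. Now $\Lambda=\Omega(n^2d^2w)=\Omega(n^3d)$, and the same argument applies with $d=\lfloor c_2n^3/T\rfloor$.
\end{proof}

\appendix
\section{Proof of Theorem~\ref{thm:upper}}\label{app}

Like the classical algorithm of Pagter and Rauhe~\cite{PR98}, ours stores the locations of many elements coarsely and those of a few elements precisely. Append indices so that the keys are distinct integers. Assume that $S$ is a power of 2, and put $r=\lfloor S/\log n\rfloor=\Omega(\log^2n)$.

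\paragraph*{Subroutines}
Let $H$ be a stored set of $d$ indices. Call an index of $H$ \emph{marked} if its key lies in a given interval. Each of the following uses $O(S)$ qubits.

\emph{Test$(\kappa)$} answers ``low'' if at most $\kappa/2$ indices are marked and ``high'' if more than $\kappa$ are. Amplitude estimation~\cite{BHMT02} with a majority vote does this with error $n^{-4}$ and $O(\sqrt{d/\kappa}\,\log n)$ queries.

\emph{Find} returns all marked indices, given that there are at most $r$. Following~\cite{BCWZ99}, for $j=\min(r,d),\dots,1$, run the exact version of Grover search~\cite{BHMT02} that assumes $j$ solutions, on the marked indices not yet found, and check its answer. By induction at most $j$ remain before round $j$, and if exactly $j$ remain then one is found with certainty. The cost is $\sum_jO(\sqrt{d/j})=O(\sqrt{dr})$ queries.

\emph{Scan$(\kappa)$}, for $r/2\le\kappa\le S$, visits all marked indices, given that there are at most $\kappa$. Split $H$ into $P$ parts by a fresh $\ell$-wise independent hash function, where $\ell=\lceil5\log n\rceil$ and $P$ is a power of 2 in $[4\kappa/r,8\kappa/r]$. A given part has more than $r$ marked indices with probability at most $\binom\kappa\ell P^{-\ell}/\binom r\ell\le2^{-\ell}$. Run Find on each part in turn, reusing its space. By Cauchy--Schwarz the cost is $O(\sqrt{Pdr})=O(\sqrt{d\kappa})$ queries.

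\paragraph*{The algorithm}
Let $\kappa_j=S/2^j$, and let $J=O(\log\log n)$ be least with $\kappa_J\le r$. The \emph{$j$-cells} partition $[n]$ into at most $2^jS$ intervals of at most $\lceil n/(2^jS)\rceil$ indices each. A \emph{$j$-task} is to output, in order, the keys in an interval $(u,v]$ that contains at most $\kappa_j$ keys. It comes with the union $H$ of the $j$-cells that hold those keys. Thus $|H|\le d_j:=n/4^j+\kappa_j$. Since $H$ consists of at most $\kappa_j$ out of $4^j\kappa_j$ cells, it takes $O((j+1)\kappa_j)$ bits to store. The whole problem is a single $(-1)$-task, with $H=[n]$ and $d_{-1}=n$.

A $J$-task is done by one call to Find. For $0\le j\le J$, a $(j-1)$-task is done by repeating the following until $u=v$.
\begin{enumerate}
\item If Test$(\kappa_j)$ answers ``low'' on $(u,v]$, put $v'=v$. Otherwise use binary search to find $v'$ such that it answers ``low'' on $(u,v']$ and ``high'' on $(u,v'+1]$.
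\item Use Scan$(\kappa_j)$ on $H$ to record the $j$-cells that hold keys in $(u,v']$.
\item Do the resulting $j$-task, and set $u=v'$.
\end{enumerate}
If the tests are correct, then $(u,v']$ contains at most $\kappa_j$ keys, and at least $\kappa_j/2$ keys unless $v'=v$. A counter supplies the rank of each output.

\paragraph*{Analysis}
The number of $j$-tasks exceeds the number of $(j-1)$-tasks by at most $2n/\kappa_j$, so it is $O(n/\kappa_j)$. Creating one costs
\[
O\Big(\sqrt{d_{j-1}/\kappa_j}\,\log^2n+\sqrt{d_{j-1}\kappa_j}\Big)=O\Big(\sqrt{d_{j-1}\kappa_j}\Big)
\]
queries, because $\kappa_j>r/2=\Omega(\log^2n)$. The same bound covers the call to Find in a $J$-task. The total number of queries is
\[
\sum_{j=0}^JO\Big(n\sqrt{d_{j-1}/\kappa_j}\Big)=\sum_{j=0}^JO\Big(\frac{n^{3/2}}{\sqrt{2^jS}}+n\Big)=O\Big(\frac{n^{3/2}}{\sqrt S}\Big),
\]
where the last step uses $S\le n/\log n$. Only one task of each level is active at a time, so the space is $O(S)+\sum_jO((j+1)\kappa_j+\log n)=O(S)$. There are $O(n\log n)$ tests and hash parts in all, so the probability that any of them fails is $O(1/n)$. The algorithm aborts if it exceeds the stated time or space. Its cumulative memory is $O(TS)=O(n^3/T)$.\qed

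\end{document}
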